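# Restricted isometries from group orbits with a single logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gilles and Führ proved that $m\gtrsim Ks\log^2(Ks)\log^2 n$ measurements along a fixed part of a random group orbit give the restricted isometry property of order $s$. Here $K$ depends on the representation and on the sampling set. We prove that, under the same hypotheses,
$$m\gtrsim Ks\big(\log n+\log s\,(\log\log s)^2\big)$$
measurements suffice. This is already new for partial random circulant matrices, where it improves the Krahmer–Mendelson–Rauhut bound $s\log^2s\log^2n$ for every sampling set. For bounded $K$ it has the optimal order $s\log(en/s)$ whenever $\log s\le \log n/(\log\log n)^2$. We also show that $s\log s\log\log s$ measurements can be necessary. The bound is therefore within a factor $\log\log s$ of the best possible.

## 1. Introduction

Let $n\ge2$. Throughout, $\xi$ is a complex random vector with independent, mean zero, variance one, subgaussian entries. Let $U_1,\dots,U_m$ be fixed unitary $n\times n$ matrices, and put
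$$\Phi x=m^{-1/2}\big(\langle x,U_i\xi\rangle\big)_{i\le m}.$$
Let $K$ be a number such that
$$\sum_{i=1}^m|(U_iy)_j|^2\le K\|y\|_2^2\qquad(y\in\mathbb C^n,\ 1\le j\le n).\tag{1}$$
The restricted isometry constant $\delta_s$ is the maximum of $|\|\Phi x\|_2^2-1|$ over $s$-sparse unit vectors $x$. We abbreviate "restricted isometry property" to RIP.

In [4], the $U_i$ are the matrices $\pi(g)$, $g\in\Omega$, where $\pi$ is a unitary projective representation of a finite group and $\Omega$ is a fixed sampling set. Condition (1) is the hypothesis of that paper, with $K=C_{\widetilde\Omega,\pi}$. For the left regular representation of any finite group, $K=1$ works for every $\Omega$. Cyclic groups give partial random circulant matrices.

### Previous results

For a fixed sampling set, the best bound I know of is that of Gilles and Führ [4]: $\delta_s\le\delta$ with probability at least $1-2\eta$ if
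$$m\gtrsim\delta^{-2}Ks\max\{\log^2(Ks)\log^2n,\ \log(1/\eta)\}.\tag{2}$$
The circulant case is due to Krahmer, Mendelson and Rauhut [8].

More is known when the sampling set is random. At fixed distortion the results are as follows.

* Huang, Pang and Xu [7] obtain the RIP for circulant matrices with $m\gtrsim s\log^2s\log n$, for bounded generators and $s\lesssim n/\log^4n$.
* Mendelson, Rauhut and Ward [9] obtain the robust null space property, which is weaker than the RIP. They need $m\gtrsim s\log(en/s)$ for $s\lesssim\sqrt{n/\log n}$, and essentially $m\gtrsim s\log^2s\log\log s\log n$ for larger $s\lesssim n/\log^4n$.
* For the related model of randomly sampled Fourier or Hadamard matrices, Burstein, Iosevich and Krause [2] recently obtained the RIP with $m\gtrsim s\log(2s)\log(2en/s)$. This matches the lower bound of [1] for that model.

### New results

**Theorem 1.** Assume (1). Let $1\le s\le n$ and $\delta,\eta\in(0,1)$. If
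$$m\ge C\delta^{-2}Ks\Big[\log\frac n\eta+\log(es)(\log\log16s)^2+\log\frac{es}\delta\,\log\frac1\delta\Big],\tag{3}$$
then $\delta_s\le\delta$ with probability at least $1-\eta$. The constant $C$ depends only on the subgaussian constant of the entries of $\xi$.

Condition (1) forces $m\le Kn$. Hence, whenever (2) holds with $Ks\ge2$, the bracket in (3) is $O(\log^2n+\log(1/\eta))$. Theorem 1 thus contains (2), up to the constant.

For fixed $\delta$ and $K$ and for $s=n^a$, $0<a<1$, it replaces $s\log^4n$ by $s\log n(\log\log n)^2$. For $\log s\le\log n/(\log\log n)^2$ it gives $m\asymp s\log(en/s)$, an order that no matrix can improve [3, Chapter 10].

That order cannot be attained for all $s$.

**Theorem 2.** Consider the regular representation of $\mathbb F_2^d$, let $\Omega$ be a subgroup of order $m$, and let $\xi$ be a real standard Gaussian vector. If $s\le2^d$ is a sufficiently large power of two and $m\le\frac14s\log s\log\log s$, then $\delta_s\ge3/4$ with probability at least $1-2s^{-1/2}$.

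So for $K=1$ and small fixed $\delta$, the best general bound lies between the orders
$$s(\log n+\log s\log\log s)\qquad\text{and}\qquad s\big(\log n+\log s(\log\log s)^2\big).$$
I do not close this last gap.

Theorem 1 follows from a more general estimate. We write $\|\cdot\|$ for the operator norm and $A_z=\sum_jz_jA_j$.

**Theorem 3.** Let $A_1,\dots,A_n\in\mathbb C^{m\times N}$, where $N\le n$, and let $\xi$ have $N$ entries. Let $0<F\le M$ and $1\le s\le\min(n,M)$. Suppose that
$$\|A_j\|\le1,\qquad\|A_z\|_{HS}^2\le F\|z\|_2^2\quad(z\in\mathbb C^n),\qquad\sum_jA_j^*A_j\preceq MI.\tag{4}$$
Put
$$\Gamma=\log(n/\eta)+\log(eM)\big[\log(eM/s)+(\log\log16s)^2\big].$$
With probability at least $1-\eta$, every $s$-sparse unit vector $x$ satisfies
$$\big|\|A_x\xi\|_2^2-\|A_x\|_{HS}^2\big|\le C\big(\sqrt{Fs\Gamma}+s\Gamma\big).$$

For example, the $m^2$ time-frequency shifts on $\mathbb C^m$ satisfy (4) with $F=m$ and $M=m^2$. Random Gabor synthesis matrices therefore have $\delta_s\le\delta$ once $m\gtrsim\delta^{-2}s(\log^2m+\log(1/\eta))$. This removes a factor $\log^2s$ from the corresponding bound in [8].

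### Method

The proof of (2) does not use the third condition in (4). We use it to split a sparse vector into pieces supported on small sets that have short descriptions. Later pieces have larger supports, but an asymmetric Khintchine inequality compensates for their larger entropy. We then approximate the vector by a chain whose total description length is controlled by one convex potential. Finally, we sum the quadratic form along the chain using its 2-variation.

Several ingredients adapt known ideas.

* Sharing one potential among all scales goes back to Talagrand's ellipsoid theorem and to van Handel's interpolation method [6]. An entropic version is central to [2].
* The random approximations are variants of Maurey's empirical method.
* Lemma 6 uses matrix multiplicative weights [12].
* Lemma 7 is a variant of the Young [13] and Rademacher–Menshov summation arguments.
* Theorem 2 uses a second moment count of subspaces, as in [1, 5].

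## 2. Notation and reductions

Implicit constants depend only on the subgaussian constant. We write $z|_E$ for $z$ with the coordinates outside $E$ set to zero, and $z(E)=\sum_{j\in E}z_j$.

For nonnegative vectors let
$$D(z\|y)=\sum_j\big(z_j\log(z_j/y_j)-z_j+y_j\big)\in[0,\infty].$$
This is the relative entropy between the product Poisson laws with means $z$ and $y$. We use two standard inequalities for probability measures $P,P'$:
$$\mathbb E_Pf\le\mathrm{KL}(P\|P')+\log\mathbb E_{P'}e^f,\qquad P(E)\log\frac1{P'(E)}\le\mathrm{KL}(P\|P')+\log2.\tag{5}$$

### Theorem 3 implies Theorem 1

Put $A_jy=K^{-1/2}((U_iy)_j)_{i\le m}$ and $F=M=m/K$. By (1), $\|A_j\|\le1$. Unitarity gives $\|A_z\|_{HS}^2=M\|z\|_2^2$ and $\sum_jA_j^*A_j=MI$. Also $\|\Phi x\|_2^2=M^{-1}\|A_{\bar x}\xi\|_2^2$. With $L=M/s\ge1$, Theorem 3 gives
$$\delta_s\lesssim\sqrt{\Gamma/L}+\Gamma/L.$$

Let $\Gamma_0$ be the bracket in (3), and put $\sigma=\log(es)\le\Gamma_0$. Write $L=R\sigma\delta^{-2}$, so that $R\ge C$ by (3). We have
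$$\log(eM)\le\sigma+\log(eL),\qquad\log(eL)\le\log(eR)+\log\log16s+2\log(1/\delta).$$
Since $(\log\log16s)^2\lesssim\sigma$, it follows that $\Gamma\lesssim\Gamma_0+\sigma\log^2(eR)$. Therefore
$$\Gamma/L\lesssim\delta^2\big(C^{-1}+R^{-1}\log^2(eR)\big),$$
and a sufficiently large $C$ gives $\delta_s\le\delta$. ∎

### Reduction of Theorem 3

For each support of size $s$, take a $1/4$-net of the corresponding complex unit sphere with at most $9^{2s}$ points. The supremum of the modulus of a Hermitian form on that sphere is at most twice its maximum on the net.

Replace each $A_j$ by the four matrices $\pm A_j,\pm iA_j$. Split each net vector into the positive and negative parts of its real and imaginary parts, and divide by $\sqrt{2s}$. This changes $(n,s,F,M)$ to $(4n,2s,2F,4M)$, and changes $\Gamma$ by a bounded factor. After renaming the parameters we are in the following setting, which is in force in Sections 4–6.

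The matrices $B_1,\dots,B_n$ satisfy (4) for real $z$. The finite set $\mathcal X$ consists of nonnegative $s$-sparse vectors, and
$$\|x\|_2^2\le1/s,\qquad\|x\|_1\le1\quad(x\in\mathcal X),\qquad\log|\mathcal X|\lesssim s\log n.$$
Define a symmetric bilinear form on $\mathbb R^n$ by
$$Q(w,z)=\operatorname{Re}\big(\xi^*B_z^*B_w\xi-\operatorname{tr}B_z^*B_w\big).$$
It suffices to show that, with probability at least $1-\eta$,
$$\max_{x\in\mathcal X}|Q(x,x)|\lesssim\sqrt{F\Gamma/s}+\Gamma.\tag{6}$$

## 3. Four general lemmas

We use the Hanson–Wright inequality [10] in the form
$$\|\xi^*W\xi-\operatorname{tr}W\|_{L^k}\lesssim\sqrt k\,\|W\|_{HS}+k\|W\|\qquad(k\ge1).\tag{7}$$
It is usually stated for real entries. For $\xi=a+ib$, the only additional term is $a^TJb$, where $J=W-W^T$ has zero diagonal. This term equals $4\mathbb E_\varepsilon\sum_{i,j}J_{ij}\varepsilon_i(1-\varepsilon_j)a_ib_j$ for independent fair $\varepsilon_i\in\{0,1\}$. For fixed $\varepsilon$ the real case applies, so (7) holds for complex entries too.

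**Lemma 4.** For a square matrix $W$ put
$$R(W)=\frac{|\xi^*W\xi-\operatorname{tr}W|}{(\|W\xi\|_2^2+\|W\|_{HS}^2)^{1/2}},\qquad R(0)=0.$$
Then $\mathbb E\exp(c_0R(W)^2)\le2$, where $c_0>0$ does not depend on $W$.

*Proof.* Fix an integer $k\ge1$. Let $\Pi$ project onto the top $\min(k,N)$ left singular vectors of $W$, and put $W'=(I-\Pi)W$. Then
$$\|W'\|\le\|W\|_{HS}/\sqrt k,\qquad|\xi^*\Pi W\xi|\le\|\Pi\xi\|_2\|W\xi\|_2,\qquad|\operatorname{tr}\Pi W|\le\sqrt k\,\|W\|_{HS}.$$
Consequently
$$R(W)\le\|\Pi\xi\|_2+\sqrt k+|\xi^*W'\xi-\operatorname{tr}W'|/\|W\|_{HS}.$$
Applying (7) to $\Pi$ and to $W'$ gives $\|R(W)\|_{L^k}\lesssim\sqrt k$. This holds for all $k$, which proves the claim. ∎

The next lemma improves the usual matrix Khintchine inequality when one of the two variances is much smaller than the other.

**Lemma 5.** Let $W_j\in\mathbb C^{d_1\times d_2}$, let $\tau_j>0$, and let $g_j$ be independent real standard Gaussians. Put
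$$v=\max\Big\{\Big\|\sum_j\tau_j^{-1}W_jW_j^*\Big\|,\ \Big\|\sum_j\tau_j^{-1}e^{\tau_j}W_j^*W_j\Big\|\Big\}.$$
Then $\mathbb E\|\sum_jg_jW_j\|\le\sqrt{8v\log(d_1+d_2)}$.

*Proof.* For real $a,b$ and $\tau>0$,
$$\frac{e^a-e^b}{a-b}\le\frac{e^a+e^{\tau}e^b}{\tau},$$
where the left side is $e^a$ if $a=b$. This is clear if $a\ge b+\tau$. Otherwise, use that the left side increases with $a$ and compare with $a=b+\tau$.

Put $E_j=\begin{pmatrix}0&W_j\\0&0\end{pmatrix}$. Let $H$ be Hermitian with eigenvalues $h_a$. In an eigenbasis of $H$, the second derivative of $\operatorname{tr}\exp$ at $H$ in the direction $E_j+E_j^*$ is
$$\sum_{a,b}|(E_j+E_j^*)_{ab}|^2\frac{e^{h_a}-e^{h_b}}{h_a-h_b}\le4\sum_{a,b}|(E_j)_{ab}|^2\frac{e^{h_a}-e^{h_b}}{h_a-h_b}\le\frac4{\tau_j}\operatorname{tr}\big[e^H(E_jE_j^*+e^{\tau_j}E_j^*E_j)\big].$$
The sum of these bounds over $j$ is at most $4v\operatorname{tr}e^H$.

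Let $X=\sum_jg_j(E_j+E_j^*)$ and $f(t)=\mathbb E\operatorname{tr}e^{\sqrt tX}$. Gaussian integration by parts gives $f'\le2vf$. Hence
$$\mathbb E\Big\|\sum_jg_jW_j\Big\|=\mathbb E\lambda_{\max}(X)\le\frac{\log f(t)}{\sqrt t}\le\frac{\log(d_1+d_2)+2vt}{\sqrt t}.$$
Now optimize over $t$. ∎

**Lemma 6.** Let $P_1,\dots,P_n$ be $N\times N$ matrices with $0\preceq P_j\preceq I$ and $\sum_jP_j\preceq MI$. Let $q\ge1$ be an integer and $0<\varepsilon\le1/(8q^2)$. There is a family of at most $2nN^{8q}$ subsets of $[n]$, each of size at most $M/\varepsilon$, with the following property. For every unit vector $v$, some member contains all but at most $2M\varepsilon$ elements of
$$J_v=\{j:v^*P_jv\ge1/q\}.$$

*Proof.* For Hermitian $X$ put
$$\rho_j=\operatorname{tr}(e^XP_j)/\operatorname{tr}e^X,\qquad H(X)=\{j:\rho_j>\varepsilon\}.$$
Since $\sum_j\rho_j\le M$, we have $|H(X)|\le M/\varepsilon$.

Consider the following Markov chain. For each $j$ with $0<\rho_j\le\varepsilon$, move from $X$ to $X+\theta_jP_j$ with probability $\rho_j/(2M)$, where $\theta_j=\frac12\log(1/\rho_j)\ge1$. With the remaining probability, which is at least $1/2$, stop and output $H(X)$.

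Fix $v$. Call a set *good* if it misses at most $2M\varepsilon$ elements of $J_v$. Put $\Delta(X)=\log\operatorname{tr}e^X-v^*Xv\ge0$. We claim that the chain started at $X$ outputs a good set with probability at least $\frac12e^{-8q\Delta(X)}$. We use induction on $\lfloor2q\Delta(X)\rfloor$.

The claim is clear if $H(X)$ is good. Otherwise, more than $2M\varepsilon$ indices $j\in J_v$ have $0<\rho_j\le\varepsilon$. For each of them, the Golden–Thompson inequality and $e^{\theta P_j}\preceq I+(e^\theta-1)P_j$ give
$$\operatorname{tr}e^{X+\theta_jP_j}\le\operatorname{tr}(e^Xe^{\theta_jP_j})\le(1+\sqrt{\rho_j})\operatorname{tr}e^X.$$
Thus
$$\Delta(X+\theta_jP_j)\le\Delta(X)+\sqrt\varepsilon-\theta_j/q\le\Delta(X)-\theta_j/(2q).$$
In particular, this case cannot occur when $2q\Delta(X)<1$. By induction, and since $e^{4\theta_j}=\rho_j^{-2}$, the probability of a good output is at least
$$\sum_{j\in J_v\setminus H(X)}\frac{\rho_j}{2M}\cdot\frac12\rho_j^{-2}e^{-8q\Delta(X)}\ge\frac12e^{-8q\Delta(X)}.$$
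This proves the claim.

We have $\Delta(0)=\log N$. So $2nN^{8q}$ independent runs started at $0$ all fail for a given $J_v$ with probability at most $e^{-n}$. There are at most $2^n$ distinct sets $J_v$, and a union bound finishes the proof. ∎

For a sequence $(\theta_t)$ we write $\theta[b,c)=\sum_{b\le t<c}\theta_t$.

**Lemma 7.** Let $Q$ be a symmetric bilinear form on a real vector space with a seminorm $|\cdot|$. Let $x_0,\dots,x_T$ be vectors, and let $a_t,\theta_t,\alpha_t\ge0$ for $0\le t<T$. Suppose that for all $0\le b<c\le T$ and $0\le i,j\le b+1$,
$$|Q(x_i-x_j,x_c-x_b)|\le|x_i-x_j|\,\big(a_b+\theta[b,c)^{1/2}+\alpha[b,c)\big).\tag{8}$$
For a partition $0=t_0<\dots<t_p=T$ write $d_k=x_{t_{k+1}}-x_{t_k}$. Let $V^2$ be the maximum of $\sum_k|d_k|^2$ over all partitions, and put
$$\gamma=\|a\|_2+\log(2T)\|\theta\|_1^{1/2}+\|\alpha\|_1.$$
Then every partition satisfies $\sum_k|Q(d_k,d_k)|\lesssim V\gamma$.

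*Proof.* Each subpath $x_{t_k},\dots,x_{t_{k+1}}$ inherits (8). The corresponding quantities $V_k,\gamma_k$ satisfy $\sum V_k^2\le V^2$ and $\sum\gamma_k^2\le3\gamma^2$. By Cauchy–Schwarz, it suffices to treat the partition $0<T$. By (8) we may assume $V>0$.

With $\Delta_t=x_{t+1}-x_t$,
$$Q(x_T-x_0,x_T-x_0)=\sum_tQ(\Delta_t,\Delta_t)+2\sum_tQ(x_t-x_0,\Delta_t).$$
The first sum is $O(V\gamma)$ by (8) and Cauchy–Schwarz.

For the second sum, let $V^2\varphi(t)$ be the analogue of $V^2$ for the path $x_0,\dots,x_t$. Then $\varphi$ increases from $0$ to $1$, and
$$|x_c-x_b|^2\le V^2(\varphi(c)-\varphi(b))\qquad(b\le c).$$
Let $\upsilon$ be uniform on $[0,1)$. For $l\ge-1$, split $\{0,\dots,T-1\}$ into intervals, called $l$-blocks, according to the value of $\lfloor2^l(\varphi(t)+\upsilon)\rfloor$. These partitions are nested. Let $f_l(t)$ be the first element of the $l$-block containing $t$.

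We have $f_{-1}(t)=0$. For large $l$ we have $|x_t-x_{f_l(t)}|=0$, so $Q(x_t-x_{f_l(t)},\Delta_t)=0$ by (8). Telescoping in $l$ gives
$$\sum_tQ(x_t-x_0,\Delta_t)=\sum_{l\ge0}\ \sum_{\substack{l\text{-blocks }[b,c)\\b\ge1}}Q\big(x_b-x_{f_{l-1}(b)},\,x_c-x_b\big).$$
Here $|x_b-x_{f_{l-1}(b)}|\le2^{(1-l)/2}V$. We apply (8) and estimate its three terms separately.

* The $\alpha$-terms contribute $O(V\|\alpha\|_1)$.
* There are at most $\min(2^{l+1},T)$ $l$-blocks. So the $\theta$-terms contribute at most a constant times
$$V\|\theta\|_1^{1/2}\sum_l2^{-l/2}\min(2^l,T)^{1/2}\lesssim V\|\theta\|_1^{1/2}\log(2T).$$
* Put $v_b=\varphi(b)-\varphi(b-1)$. An index $b\ge1$ begins an $l$-block with probability at most $\min(1,2^lv_b)$. So the expected contribution of the $a$-terms is at most a constant times
$$V\sum_{b\ge1}a_b\sum_l2^{-l/2}\min(1,2^lv_b)\lesssim V\sum_{b\ge1}a_b\sqrt{v_b}\le V\|a\|_2.$$

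Averaging over $\upsilon$ completes the proof. ∎

## 4. Localization and covering

We return to the setting of (6). Let $T$ be the least positive integer with $4^T\ge s$. Put
$$L=M/s,\qquad\lambda=\log(eL),\qquad\Lambda=\log(eM),$$
$$r_t=2^{-t},\qquad h_t=2^{13}sL^264^t,\qquad\kappa_t=\frac1{t+\lambda}.$$
Then $T+\lambda\lesssim\Lambda$ and $h_1+\dots+h_T\lesssim M^4$.

We use the seminorms
$$\|z\|_B=\|B_z\|,\qquad\beta(z)=\max_{\|v\|_2=1}\sum_j|z_j|\,\|B_jv\|_2.$$
They satisfy $\|z\|_B\le\beta(z)\le\|z\|_1$. For $z\ge0$ we also have $\|\sum_jz_jB_j^*B_j\|\le\beta(z)$.

**Lemma 8.** For integers $t,k\ge1$ there are families $\mathcal F_{t,k}$ of at most $n^{176k}$ subsets of $[n]$ with the following property. If $\nu\ge0$, $\|\nu\|_1\le1$ and $\|\nu\|_2^2\le1/s$, then for each $t$ there is a set $E$ with
$$\beta(\nu|_{E^c})\le r_t,\qquad|E|\le h_t,\qquad E\in\mathcal F_{t,k}\ \text{ for }k=\lfloor4^t\nu(E)\rfloor+1.$$

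*Proof.* Put $r=r_t$ and $\varepsilon=r^4/(512L)$. For each integer $1\le q\le4/r^2$, let $\mathcal H_q$ be the family given by Lemma 6 for $P_j=B_j^*B_j$. Then $|\mathcal H_q|\le n^{10q}$.

Let $\mathcal F_{t,k}$ consist of all unions $E_1\cup\dots\cup E_p$, $p\ge0$, with $E_i\in\mathcal H_{q_i}$ and $\sum q_i\le16k$. There are at most $2^{16k}$ sequences $(q_i)$, so $|\mathcal F_{t,k}|\le2^{16k}n^{160k}\le n^{176k}$.

We build $E$ greedily, starting from the empty set. Suppose that $\nu'=\nu|_{E^c}$ has $\beta(\nu')>r$. Then some unit vector $v$ satisfies
$$\int_0^1\nu'\{j:\|B_jv\|_2\ge\sigma\}\,d\sigma>r=\int_0^\infty\min\Big(1,\frac{r^2}{4\sigma^2}\Big)d\sigma.$$
Hence the left integrand exceeds $r^2/(4\sigma^2)$ at some $\sigma\in(r/2,1]$. For $q=\lceil\sigma^{-2}\rceil\le4/r^2$ this gives $\nu'(J_v)>qr^2/8$.

Some member of $\mathcal H_q$ misses at most $2M\varepsilon=sr^4/256$ elements of $J_v$. By Cauchy–Schwarz, these elements have mass at most $r^2/16$. Adding this member to $E$ therefore increases $\nu(E)$ by at least $qr^2/16$.

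The process must stop, and then $\sum q_i\le16r^{-2}\nu(E)\le16k$. It uses at most $16r^{-2}$ sets, so $|E|\le16r^{-2}M/\varepsilon=h_t$. ∎

Given disjoint sets $H_1,H_2,\dots$, put
$$D_\kappa(z\|y)=\sum_i\kappa_i\,D\big(z|_{H_i}\,\big\|\,y|_{H_i}\big).$$

**Lemma 9.** There is an absolute constant $C_0\ge1$ such that the following holds with $u_t=C_0\Lambda\lambda4^t$. Let $1\le t\le T$, let $H_1,\dots,H_t$ be disjoint with $|H_i|\le h_i$, and let $G$ be their union. Let $y\ge0$ and $l\ge1$. Then the set of $z\ge0$ supported in $G$ with
$$\|z\|_1\le2,\qquad\beta(z|_{H_i})\le2r_i\quad(i\le t),\qquad u_tD_\kappa(z\|y)\le l$$
has an $r_t$-net for $\|\cdot\|_B$ with at most $4e^{2l}$ points.

*Proof.* Write $u=u_t$ and fix $z$ in this set. Let $Y$ be supported in $G$, with independent coordinates
$$Y_j=(u\kappa_i)^{-1}\mathrm{Poi}(u\kappa_iz_j)\qquad(j\in H_i).$$
We first show that
$$\mathbb E\|Y-z\|_B\lesssim\sqrt{\Lambda\lambda/u},\tag{9}$$
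with a constant that does not depend on $C_0$.

*Step 1: reducing the dimension.* Let $\Pi$ and $\Pi'$ be the spectral projections of $\sum_{j\in G}B_jB_j^*$ and $\sum_{j\in G}B_j^*B_j$ for the interval $(1,\infty)$. Their ranks are at most $|G|F\lesssim M^5$. We may therefore regard $\widetilde B_j=\Pi B_j\Pi'$ as $d\times d$ matrices with $\log(2d)\lesssim\Lambda$.

For $w$ supported in $G$, Cauchy–Schwarz shows that $\|(I-\Pi)B_w\|$ and $\|B_w(I-\Pi')\|$ are at most $\|w\|_2$. Hence $\|B_w\|\le\|\widetilde B_w\|+2\|w\|_2$. Moreover,
$$\mathbb E\|Y-z\|_2^2\le2(T+\lambda)/u\lesssim\Lambda/u.$$
It remains to bound $\mathbb E\|\widetilde B_{Y-z}\|$.

*Step 2: symmetrization.* The difference of two independent $\mathrm{Poi}(a)$ variables is distributed as a sum of $\mathrm{Poi}(2a)$ independent signs. Symmetrizing, and then replacing signs by Gaussians, gives
$$\mathbb E\|\widetilde B_{Y-z}\|\lesssim\mathbb E\Big\|\sum_jg_jW_j\Big\|,\qquad W_j=\frac{\sqrt{X_j}}{u\kappa_i}\widetilde B_j\quad(j\in H_i),$$
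where the $X_j\sim\mathrm{Poi}(2u\kappa_iz_j)$ are independent.

*Step 3: the two variances.* Conditionally on $(X_j)$, apply Lemma 5 with $\tau_j=i/2$ for $j\in H_i$. Since $1/(\kappa_i\tau_j)\le4\lambda$,
$$\mathbb E\Big\|\sum_j\tau_j^{-1}W_jW_j^*\Big\|\le\frac{8\lambda}u\|z\|_1\le\frac{16\lambda}u.$$

For the other variance we use the matrix Laplace transform bound [11, Theorem 3.6.1]. It states that independent Hermitian matrices $Z_j$ satisfy $\mathbb E\lambda_{\max}(\sum Z_j)\le\log\operatorname{tr}\exp(\sum\log\mathbb Ee^{Z_j})$. If $X\sim\mathrm{Poi}(a)$ and $0\preceq P\preceq I$, then $\log\mathbb Ee^{XP}=a(e^P-I)\preceq2aP$. Therefore
$$\mathbb E\Big\|\sum_{j\in H_i}X_j\widetilde B_j^*\widetilde B_j\Big\|\le\log d+4u\kappa_i\beta(z|_{H_i})\lesssim u\kappa_ir_i.$$
The last step uses $u\kappa_ir_i\ge\Lambda\lambda2^i/(i+\lambda)\ge\Lambda$. Summing over $i$,
$$\mathbb E\Big\|\sum_j\tau_j^{-1}e^{\tau_j}W_j^*W_j\Big\|\lesssim\frac\lambda u\sum_ie^{i/2}2^{-i}\lesssim\frac\lambda u.$$
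Lemma 5 and Jensen's inequality now give (9).

*Step 4: counting.* Choose $C_0$ so that (9) gives $\mathbb E\|Y-z\|_B\le r_t/4$. Let $P_z$ be the law of $Y$, and define $P_y$ in the same way from $y$. Then $\mathrm{KL}(P_z\|P_y)=uD_\kappa(z\|y)\le l$.

The closed ball of radius $r_t/2$ about $z$ has $P_z$-measure at least $1/2$. By (5), it has $P_y$-measure at least $e^{-2l}/4$. Points at mutual distances greater than $r_t$ have disjoint balls, so there are at most $4e^{2l}$ of them. A maximal such set is the required net. ∎

We fix one such net for each choice of $(t,H_1,\dots,H_t,y,l)$.

## 5. The approximating chain

Everything in this section is deterministic. To each $x\in\mathcal X$ we attach a chain $0=x_0,x_1,\dots,x_T=x$. All choices are made by fixed rules.

### The pieces

Put $G_0=\emptyset$. For $1\le t<T$, apply Lemma 8 to $x|_{G_{t-1}^c}$ to obtain $E_t\in\mathcal F_{t,k_t}$, and put
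$$H_t=E_t\setminus G_{t-1},\qquad G_t=G_{t-1}\cup H_t,\qquad p_t=4^{-t}k_t.$$
Finally, put $H_T=\operatorname{supp}x\setminus G_{T-1}$, $G_T=G_{T-1}\cup H_T$ and $p_T=x(H_T)$. For every $t$ we have $|H_t|\le h_t$ and $x(H_t)\le p_t\le x(H_t)+4^{-t}$. In particular, $\sum_tp_t\le2$.

Let
$$\mathcal C=\{y\ge0:\ \operatorname{supp}y\subset G_T,\ \ y(H_i)\le p_i\text{ and }\beta(y|_{H_i})\le2r_i\text{ for all }i\le T\}.$$
This is a product of compact convex sets, one for each $H_i$. It contains $x$, because $\beta(x|_{G_{i-1}^c})\le r_{i-1}$. Summing the constraints gives
$$\beta(y|_{G_t^c})\le2r_t\qquad(y\in\mathcal C,\ 0\le t\le T).\tag{10}$$

### The potential

Let $\mu_j=2^{-i}/h_i$ for $j\in H_i$. Define a nonnegative, strictly convex function on $\mathcal C$ by
$$\Psi(y)=s\|y\|_2^2+D_\kappa(y\|\mu).$$
Using $\log(sx_j)\le sx_j$ and $\log(2^ih_i/s)\lesssim i+\lambda=1/\kappa_i$, we obtain
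$$\Psi(x)\le1+\sum_i\kappa_i\Big(s\|x|_{H_i}\|_2^2+x(H_i)\log\frac{2^ih_i}s+2^{-i}\Big)\lesssim1.\tag{11}$$

If $y$ minimizes $\Psi$ on a convex set $S\subset\mathcal C$, and $z\in S$, then
$$s\|z-y\|_2^2+D_\kappa(z\|y)\le\Psi(z)-\Psi(y).\tag{12}$$
This is the usual Pythagorean inequality for Bregman projections. Indeed, the derivative of $\Psi$ at $y$ in the direction $z-y$ is nonnegative. This forces $\operatorname{supp}z\subset\operatorname{supp}y$, since the derivative would otherwise be $-\infty$. The right side of (12) minus the left side equals that derivative.

For $r>0$ put
$$\phi(r)=\min\{\Psi(y):y\in\mathcal C,\ \|y-x\|_B\le r\}.$$
This function is nonincreasing and takes values in $[0,\Psi(x)]$. Let $z_t$ be the minimizer for $r=r_t$.

### Nested cells

Put $S_0=\mathcal C$. Whenever $S_t$ has been defined, let $y_t$ be the minimizer of $\Psi$ on $S_t$. For $1\le t<T$ put
$$l_t=\big\lfloor u_tD_\kappa\big(z_t|_{G_t}\,\big\|\,y_{t-1}|_{G_t}\big)\big\rfloor+1.$$
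In the net of Lemma 9 for $(t,H_1,\dots,H_t,y_{t-1}|_{G_t},l_t)$, choose $\zeta_t$ with $\|\zeta_t-z_t|_{G_t}\|_B\le r_t$. Define
$$S_t=\{y\in S_{t-1}:\ \|y|_{G_t}-\zeta_t\|_B\le7r_t\}.$$

By (10), $\|\zeta_t-x\|_B\le4r_t$. Using (10) again, induction on $t$ gives
$$\{y\in\mathcal C:\|y-x\|_B\le r_t\}\ \subset\ S_t\ \subset\ \{y\in\mathcal C:\|y-x\|_B\le13r_t\}\qquad(0\le t<T).$$
These inclusions for $t-1$ show that $z_t\in S_{t-1}$ and $\Psi(y_{t-1})\ge\phi(32r_t)$. By (12), $l_t$ is finite, so step $t$ is well defined, and
$$l_t\le1+u_t\big(\phi(r_t)-\phi(32r_t)\big).\tag{13}$$

Finally, put $y_T=x$ and
$$x_t=y_t|_{G_t}\quad(0\le t\le T),\qquad\omega_t=\Psi(y_{t+1})-\Psi(y_t)\quad(0\le t<T).$$
For $b<c$ we have $y_c\in S_b$. So (11) and (12) give $\omega_t\ge0$ and
$$s\|y_c-y_b\|_2^2+D_\kappa(y_c\|y_b)\le\omega[b,c),\qquad\sum_t\omega_t\lesssim1.\tag{14}$$

### Euclidean variation

For $t<T$, the cell $S_t$ is the product of a subset of $\mathbb R^{G_t}$ with the factors of $\mathcal C$ belonging to $H_{t+1},\dots,H_T$. Since $\Psi$ is a sum over coordinates, $y_t=y_0$ outside $G_t$. Thus
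$$x_c-x_b=(y_c-y_b)|_{G_c}+y_0|_{G_c\setminus G_b}.$$
By (14) and $s\|y_0\|_2^2\le\Psi(x)$, every partition $0=t_0<\dots<t_p=T$ satisfies
$$\sum_k\|x_{t_{k+1}}-x_{t_k}\|_2^2\lesssim1/s.\tag{15}$$

### Description length

The *record* at time $t<T$ is $(k_t,E_t,l_t,\zeta_t)$. The record at time $T$ is $x$ itself. A *history of length $t$* is the list of the first $t$ records of some $x\in\mathcal X$.

By the product structure just noted, a history of length $t$ determines $x_0,\dots,x_t$. For the same reason, a history of length $t-1$ together with $(k_t,E_t)$ determines $y_{t-1}|_{G_t}$. Together with $l_t$, it then determines the net from which $\zeta_t$ is chosen.

Assign the costs
$$\mathrm{cost}_t=178k_t\log n+6l_t\quad(t<T),\qquad\mathrm{cost}_T=\log|\mathcal X|,$$
and put $\ell_t=\log(n/\eta)+\sum_{i\le t}\mathrm{cost}_i$.

Given a history of length $t-1$, the sum of $e^{-\mathrm{cost}_t}$ over all possible next records is at most $1$. This is clear for $t=T$. For $t<T$, Lemmas 8 and 9 bound the sum by $\sum_{k,l\ge1}4n^{-2k}e^{-4l}\le1$. Hence
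$$\sum_{\text{histories of length }t}e^{-\ell_t}\le\eta\qquad(1\le t\le T).\tag{16}$$

The differences in (13) telescope: $\sum_t(\phi(r_t)-\phi(32r_t))\le5\Psi(x)$. Also $\sum_{t<T}r_t^2k_t\le2$ and $r_T^2s\le1$. Therefore every $x\in\mathcal X$ satisfies
$$\sum_{t=0}^{T-1}r_t^2\ell_{t+1}\lesssim\log(n/\eta)+\sum_{t=1}^Tr_t^2\,\mathrm{cost}_t\lesssim\log(n/\eta)+\Lambda\lambda.\tag{17}$$

## 6. Proof of Theorem 3

We prove (6). Define the random Hilbertian seminorms
$$\|w\|_\xi^2=\|B_w\xi\|_2^2+\|B_w\|_{HS}^2,\qquad[z]_w^2=\|B_z^*B_w\xi\|_2^2+\|B_z^*B_w\|_{HS}^2.$$
Put $R(w,z)=R(B_z^*B_w)$, in the notation of Lemma 4. This quantity does not change when $z$ is multiplied by a positive number. We have
$$|Q(w,z)|\le R(w,z)\,[z]_w,\qquad[z]_w\le\|z\|_B\|w\|_\xi.\tag{18}$$

### The good event

Take a history of length $b+1$, where $0\le b<T$. Take indices $i,j\le b+1$ and put $w=x_i-x_j$. The history and the indices determine both $w$ and $x_b$.

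For $z\ge0$, let $Y^z$ have independent coordinates $4^{-b}\mathrm{Poi}(4^bz_a)$, $a\in[n]$, independent of $\xi$. Define a random variable depending on $\xi$ by
$$Z=\mathbb E_Y\exp\big(c_0R(w,Y^{x_b}-x_b)^2\big)+\sum_{k\ge1}(2n)^{-k}\sum_{j_1,\dots,j_k\in[n]}\exp\big(c_0R(w,e_{j_1}+\dots+e_{j_k})^2\big),$$
where $e_1,\dots,e_n$ is the standard basis. Lemma 4 gives $\mathbb EZ\le4$.

By Markov's inequality and (16), with probability at least $1-\eta$ we have $Z\le4(T+1)^3e^{\ell_{b+1}}$ simultaneously for all $b$, all histories and all $i,j$. Since $T\le n$, this implies
$$\log Z\lesssim\ell_{b+1}.\tag{19}$$
Fix $\xi$ in this event, and fix $x\in\mathcal X$. All expectations below refer to auxiliary randomness.

### Verification of (8)

Let $0\le b<c\le T$, let $w$ be as above, and write $\ell=\ell_{b+1}$. Split
$$x_c-x_b=(z-x_b)+z',\qquad z=y_c|_{G_b},\quad z'=y_c|_{G_c\setminus G_b}.$$

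*The part on $G_b$.* Both $y_b$ and $y_c$ lie in $S_b$, so $\|z-x_b\|_B\le14r_b$. (For $b=0$ this part vanishes.) We have $\mathbb EY^z=z$. By independence of the coordinates and (18),
$$\mathbb E[Y^z-x_b]_w^2=[z-x_b]_w^2+4^{-b}\sum_az_a[e_a]_w^2\lesssim r_b^2\|w\|_\xi^2.$$
By (14), $D(z\|x_b)\le(T+\lambda)\,\omega[b,c)\lesssim\Lambda\,\omega[b,c)$. The first inequality in (5), together with (19), gives
$$\mathbb ER(w,Y^z-x_b)^2\lesssim\ell+4^bD(z\|x_b)\lesssim\ell+4^b\Lambda\,\omega[b,c).$$
Linearity of $Q(w,\cdot)$, (18) and Cauchy–Schwarz now yield
$$|Q(w,z-x_b)|=|\mathbb EQ(w,Y^z-x_b)|\lesssim\|w\|_\xi\Big(r_b\sqrt\ell+\sqrt{\Lambda\,\omega[b,c)}\Big).\tag{20}$$

*The part outside $G_b$.* We may assume $z'\ne0$. By (10), $\|z'\|_B\le2r_b$. Also $\|z'\|_1\le p_{b+1}+\dots+p_c$.

Put $k=\lceil\ell/\log n\rceil$. Draw $J_1,\dots,J_k$ independently from the distribution $z'/\|z'\|_1$, and let
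$$Y'=\frac{\|z'\|_1}k(e_{J_1}+\dots+e_{J_k}).$$
Then $\mathbb EY'=z'$ and
$$\mathbb E[Y']_w^2\le\|w\|_\xi^2\big(4r_b^2+\|z'\|_1^2/k\big).$$
By (19), every value of $Y'$ satisfies $R(w,Y')^2\lesssim\ell+k\log(2n)\lesssim\ell$. Therefore
$$|Q(w,z')|\lesssim\|w\|_\xi\Big(r_b\sqrt\ell+(p_{b+1}+\dots+p_c)\sqrt{\log n}\Big).\tag{21}$$

### Conclusion

By (20) and (21), condition (8) holds for the seminorm $\|\cdot\|_\xi$ with
$$a_t=Cr_t\sqrt{\ell_{t+1}},\qquad\theta_t=C\Lambda\omega_t,\qquad\alpha_t=Cp_{t+1}\sqrt{\log n}.$$
By (14), (17) and $\sum p_t\le2$, the quantity $\gamma$ of Lemma 7 satisfies
$$\gamma^2\lesssim\log(n/\eta)+\Lambda\lambda+\Lambda\log^2(2T)\lesssim\Gamma.$$

It remains to bound $V$. For every real vector $d$,
$$\|d\|_\xi^2=Q(d,d)+2\|B_d\|_{HS}^2\le|Q(d,d)|+2F\|d\|_2^2.$$
Sum this over the increments of a partition that attains $V$. Lemma 7 and (15) give $V^2\lesssim V\gamma+F/s$, so $V\lesssim\gamma+\sqrt{F/s}$.

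Finally, apply Lemma 7 to the partition $0<T$:
$$|Q(x,x)|\lesssim V\gamma\lesssim\sqrt{F\Gamma/s}+\Gamma.$$
This is (6). Theorems 3 and 1 follow. ∎

## 7. Proof of Theorem 2

If $m<s$, then $\Phi$ annihilates a nonzero $s$-sparse vector and $\delta_s\ge1$. So assume that $L=m/s=2^l\ge1$.

For $x$ supported in $\Omega$ we have $(\Phi x)_g=m^{-1/2}\sum_{h\in\Omega}x_h\xi_{g+h}$ for $g\in\Omega$. The characters $\chi$ of $\Omega$ are orthogonal eigenvectors of this map. The eigenvalues
$$g_\chi=m^{-1/2}\sum_{h\in\Omega}\xi_h\chi(h)$$
are independent standard Gaussians.

Let $U$ be an $l$-dimensional affine subspace of the dual group of $\Omega$. The nonzero vector $x=\sum_{\chi\in U}\chi$ is supported on $m/L=s$ points. If $|g_\chi|\le1/2$ for all $\chi\in U$, then $\|\Phi x\|_2^2\le\frac14\|x\|_2^2$, and so $\delta_s\ge3/4$.

Let $X$ count the subspaces $U$ with this property, and put $p=\mathbb P(|g_\chi|\le1/2)>1/e$. Let $U,U'$ be independent uniformly random $l$-dimensional affine subspaces. By Chebyshev's inequality,
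$$\mathbb P(X=0)\le\frac{\operatorname{Var}X}{(\mathbb EX)^2}=\mathbb E\,p^{-|U\cap U'|}-1.$$

Any $j+1$ given affinely independent points lie in $U'$ with probability at most $(L/m)^{j+1}$. The subspace $U$ contains at most $L^{j+1}$ such tuples. Hence $U\cap U'$ has dimension $j$ with probability at most $(L/s)^{j+1}$. Since $2^j/(j+1)$ is nondecreasing in the integer $j\ge0$,
$$\mathbb P(X=0)\le\sum_{j=0}^le^{2^j}(L/s)^{j+1}\le\sum_{j\ge0}\Big(e^{L/(l+1)}\frac Ls\Big)^{j+1}.$$

By hypothesis, $L\le\frac14\log s\log\log s$. For large $s$ this gives $L\le s^{1/4}$. It also gives $L/(l+1)\le\frac14\log s$, because either $L\le\frac14\log s$ or $l+1\ge\log\log s$. The last sum is therefore at most $\sum_{j\ge0}s^{-(j+1)/2}\le2s^{-1/2}$. ∎
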